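\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\hG}{\widehat G}
\newcommand{\hGa}{\widehat\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Centrality for anisotropic groups]{Centrality of the congruence
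subgroup kernel for quaternion algebras and for groups of Hermitian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 20H05; Secondary 22E40, 11R52, 14G35}

\begin{abstract}
We prove the higher rank case of Serre's congruence subgroup conjecture
for the norm one group of every quaternion algebra over a number field.
We also treat $S$-arithmetic groups of Hermitian type when $S$ contains
a finite place.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that the congruence subgroup kernel is central for
two families of groups, with no assumption of isotropy over the ground
field. Throughout, $G$ is an absolutely almost simple simply connected
group over a number field $K$, and $S$ is a finite set of places containing
the archimedean ones. We assume that $G$ is isotropic at every finite place
in $S$. Serre's conjecture \cite{Se} predicts that the congruence subgroup
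kernel $C$ is finite when $\sum_{v\in S}\rank_{K_v}G\geq 2$. The terms used
here are recalled in section 2.

\begin{theorem}\label{quaternion}
Let $D$ be a quaternion algebra over $K$ and let $G=SL_1(D)$. Suppose that
$D$ splits at two or more places of $S$. Then $C$ is finite, and central in
the arithmetic completion $\hG$ of $G(K)$. If one of these places is not
complex, then $C$ is trivial.
\end{theorem}

This is the whole of the higher rank conjecture in type $A_1$ over number
fields. Up to commensurability, it covers all irreducible lattices in
$SL_2(\R)^a\times SL_2(\C)^b$ with $a+b\geq2$. It also shows that every
subgroup of finite index in the group of Hamilton quaternions of norm one
over $\Z[1/pq]$ is a congruence subgroup, for distinct odd primes $p,q$.

Our second result applies in any absolute rank. In it, (MP) stands for the
Margulis--Platonov description of the normal subgroups of $G(K)$.

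\begin{theorem}\label{hermitian}
Suppose that $K$ is totally real, that $G(K\otimes\R)$ is not compact, and
that its symmetric space is Hermitian. Suppose that $S$ contains a finite
place and that $G(K)$ satisfies {\rm(MP)}. Then $C$ is central, and in fact
trivial.
\end{theorem}

Both proofs play centralisers against a large quotient of $C$. If $C$ is
not central, then a random element $t$ of a suitable deep subgroup of
$G(O_S)$ commutes with nothing that is non-central modulo a chosen prime
(section 3). For a quaternion algebra of higher rank, the field $K(t)$
usually has two independent units of norm one. Genus theory shows that they
are rarely both $\pm1$ modulo many chosen primes (section 4). These two facts
are compared in section 5. Theorem \ref{hermitian} is proved in section 6,
where the commuting elements come from the Galois action on special points
of non-congruence covers of a Shimura variety.

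\begin{remark}
For $K$-isotropic groups the conjecture is a theorem of Raghunathan
\cite{R1}, \cite{R2}, the case of $SL_2$ being due to Serre \cite{Se}.
Venkataramana \cite{V} gave a short proof of centrality for isotropic groups
when $S$ consists of the archimedean places. Many anisotropic groups
are also known to satisfy the conjecture; see the survey \cite{PR2}. For
$SL_1(D)$ with $D$ a division algebra, the earlier results that we know of
require $S$ to be infinite. After work of Prasad and Rapinchuk \cite{PR3}
and of Radhika and Raghunathan, among others, Rapinchuk \cite{Ra} treated all $S$ of
positive Dirichlet density. He records there that the case of finite $S$
is open even for quaternion algebras. As far as we know, Theorem
\ref{hermitian} is new for special unitary groups in three variables, for
most special unitary groups over division algebras, and for the groups of
types $E_6$ and ${}^{3,6}D_4$ that it covers, when these are anisotropic.
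\end{remark}

\begin{remark}
Property (MP) is known for isotropic groups and for all inner forms of type
$A$ (see \cite[3.5]{PR2}). The preprint \cite{O} proves it in general, and
so removes this hypothesis from Theorem \ref{hermitian}. We do not use
\cite{O} in any proof.
\end{remark}

\begin{remark}
Several of our tools are borrowed. The passage to a power of a finite simple
group goes back to Rapinchuk (see \cite[Proposition 2.9]{PR3}). Lemma
\ref{criterion} is a form of \cite[Theorem 3.1]{PR3}. Lemma \ref{density}
adapts the arguments of \cite[Proposition 2.5]{PR3} and \cite{Ra}. The
commutator device in Lemma \ref{diameter} is standard in the study of
diameters (cf.\ \cite{BS}). The use of covers of Shimura curves to study
finite quotients of $S$-arithmetic groups is due to Ihara \cite{Ih}.
\end{remark}

\begin{remark}
We do not prove Serre's conjecture in general. For instance, $SL_1(D)$ with
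$D$ of degree at least three is not covered. The proof of Theorem
\ref{quaternion} uses the fact that the norm one units of a quadratic
extension, modulo squares, are described by divisors of the discriminant.
We have no substitute for this for tori of higher dimension. We also say
nothing about function fields, or about the rank one part of the conjecture.
\end{remark}

\section{Generalities}

\subsection{The congruence subgroup kernel}

Let $O_S$ be the ring of $S$-integers and $\G=G(O_S)$. We assume that
$\sum_{v\in S}\rank_{K_v}G\geq2$. The subgroups of finite index in $\G$
define a topology on $G(K)$, whose completion is $\hG$. By strong
approximation, the completion for the congruence topology is the group
$G(\A^S)$ of adelic points outside $S$. There is an exact sequence
\[ 1\ra C\ra \hG\stackrel{\pi}{\ra} G(\A^S)\ra 1 ,\]
which splits over $G(K)$. The group $C$ is profinite, $\pi$ is open and
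proper, and the profinite completion $\hGa$ is an open subgroup of $\hG$
containing $C$.

For a set $V$ of places, $G_V$ is the restricted product of the $G(K_v)$,
$v\in V$. Let $\cA$ be the finite set of finite places at which $G$ is
anisotropic. Property (MP) says that every non-central normal subgroup of
$G(K)$ is the inverse image of an open normal subgroup of $G_\cA$. We assume
it from now on. We use the following known results.

\begin{enumerate}
\item[(G1)] For $v\notin S\cup\cA$, the group $G(K_v)$ is perfect, and simple
modulo its centre \cite[7.2]{PlR}. So if $V$ is disjoint from $S\cup\cA$,
then $G_V$ is topologically perfect and has no proper open subgroup of
finite index.
\item[(G2)] The closure $C_1$ of $[\hG,C]$ has finite index in $C$. The
quotient $Z=C/C_1$ is dual to the metaplectic kernel. It is trivial if $S$
contains a finite place, or a real place $v$ with $G(K_v)$ not simply
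connected (\cite{PR1}; see \cite[3.6 and Theorem 3]{PR2}).
\item[(G3)] Let $J\subset C$ be a closed normal subgroup of $\hG$. If the
image under $\pi$ of the centraliser of $C/J$ contains $G(K_v)$ for all
$v\notin S\cup\cA$, then $C/J$ is central in $\hG/J$
\cite[Proposition 2.5]{PR3}. By (G1), this applies whenever $C/J$ is finite.
\end{enumerate}

By (G2), only centrality has to be proved in Theorems \ref{quaternion} and
\ref{hermitian}. \emph{For the rest of the paper we suppose that $C$ is not
central}, and we seek a contradiction.

\subsection{Active places}

\begin{notation}
As $C_1\neq1$, it has an open normal subgroup $N_0$ such that
$\Phi=C_1/N_0$ is a finite simple group, possibly abelian. Let $J$ be the
intersection of the $\hG$-conjugates of $N_0$, and put
\[ E=\hG/J,\qquad C'=C/J,\qquad F=C_1/J .\]
Then $C'$ has finite exponent. If $\Phi$ is abelian, so is $F$. Otherwise
$F$ is a product of copies of $\Phi$, indexed by the conjugates of $N_0$.

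Let $I$ be the set of $C$-orbits in the set of $\hG$-conjugates of $N_0$.
The group $G(\A^S)$ acts transitively on $I$, with open stabilisers. We call
a place $v\notin S\cup\cA$ \emph{active} if $G(K_v)$ acts non-trivially on
$I$. Since $G(K_v)$ is normal in $G(\A^S)$, it then fixes no point of $I$.
For a regular semi-simple $t\in G(K)$, we write $T_t$ for the maximal torus
containing it, and $Z_E(t)$ for its centraliser in $E$.
\end{notation}

\begin{lemma}\label{exists}
There is an active place.
\end{lemma}

\begin{proof}
If not, the compact group $G_\cA$ is transitive on $I$, so $I$ is finite.
Then $C/J$ is finite, hence central by (G3). This gives
$C_1\subset J\subset N_0$, which is false.
\end{proof}

\begin{lemma}\label{criterion}
Let $v\notin S\cup\cA$ and $n\geq1$. Suppose that the regular semi-simple
$t\in\G$ for which $\pi(Z_E(t))$ contains all $n$-th powers in $T_t(K_v)$ are
dense in $\hGa$. Then $v$ is not active.
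\end{lemma}

\begin{proof}
Fix a maximal $K_v$-torus $T$, and $x\in T(K_v)$ of infinite order. Let
$c\in F$. The conjugation map $G(K_v)\times T(K_v)^{\rm reg}\ra G(K_v)$ is
open, and $\pi$ maps neighbourhoods of $c$ onto neighbourhoods of $1$. So we
can find elements $t_i$ as in the statement, with $t_i\ra c$ in $E$ and
$T_{t_i}=b_iTb_i^{-1}$, where $b_i\ra1$ in $G(K_v)$. Choose
$e_i\in Z_E(t_i)$ lifting $b_ix^nb_i^{-1}$. Since $\pi$ is proper, the $e_i$
have a limit point. Thus \emph{every $c\in F$ commutes with some lift of
$x^n$.}

If $\Phi$ is not abelian, apply this to an element $c\neq1$ of a single
factor of $F$. It follows that $x^n$ acts trivially on $I$. If $\Phi$ is
abelian, then $\hG/C_1$ acts on $F$. All lifts of $x^n$ to this group have
the same $(\#Z)$-th power, which therefore acts trivially on $F$. In both
cases a non-central element of $G(K_v)$ acts trivially on $I$, and we
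conclude by (G1).
\end{proof}

\section{Quaternion algebras}

In sections 3 to 5, $G=SL_1(D)$. The case $D=M_2(K)$ is in \cite{Se}, so we
assume that $D$ is a division algebra. We take $\G=\cO^1$, where $\cO$ is a
maximal $O_S$-order. This is a cocompact lattice in $G_S$.

\subsection{Most places are active}

\begin{lemma}\label{density}
The set $V$ of places outside $S\cup\cA$ which are not active has Dirichlet
density zero.
\end{lemma}

\begin{proof}
Let $V'$ be the set of places outside $S\cup V$. Let $E_V$ and $E_{V'}$ be the
inverse images in $E$ of $G_V$ and $G_{V'}$.

Each point of $I$ defines an open normal subgroup of $C$, namely the
intersection of its members. These subgroups are normalised by $E_V$, and
their intersection is $J$. If $N$ is the intersection of finitely many of
them, the kernel of the action of $E_V$ on $C/N$ maps onto $G_V$, by (G1). By
compactness, the centraliser $W$ of $C'$ in $E_V$ maps onto $G_V$. For
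$e\in E_{V'}$, the map $w\mapsto[w,e]$ is a homomorphism from $W$ to the
centre of $C'$. Hence the closure $W'$ of $[W,W]$ centralises $E_{V'}$. It
also maps onto $G_V$, so $E=E_{V'}W'$.

Let $t\in\G$ be non-central, $T=T_t$ and $s\in T(K)$. Write $s=s'w_1$ and
$t=t'w_2$, with $s',t'\in E_{V'}$ and $w_1,w_2\in W'$. Since
$[s',t'][w_1,w_2]=1$, the element $[s',t']$ lies in $E_{V'}\cap W'$. So it
lies in $C'$ and commutes with $s'$. If $n_0$ is the exponent of $C'$, then
$s'^{\,n_0}$ commutes with $t'$, and hence with $t$. Therefore
\begin{equation}\label{closure}
\pi(Z_E(t))\ni y^{n_0}\quad\text{for all $y$ in the closure of $T(K)$ in }G_{V'}.
\end{equation}

Suppose that $V$ has upper Dirichlet density $\delta>0$. Compute densities
along a sequence of exponents tending to $1$ which realises $\delta$. Pass to
a subsequence along which the mean $a_L$ of $1_V\chi_L$ exists for every
quadratic extension $L/K$, where $\chi_L$ is the character of $L$. The
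$\chi_L$ are orthonormal for these densities, so $\sum a_L^2\leq1$ by
Bessel's inequality. Thus for $L$ outside a finite set $\mathcal L$, the
primes of $V$ which split in $L$ have upper density at least $\delta/4$.

For such an $L$, an abelian extension of $L$ in which all places above
$S\cup V$ split completely has degree at most $2/\delta$. By class field
theory, the closure of $L^*$ in the group of ideles of $L$ above $V'$ has
index at most $2/\delta$. Now let $L=K(t)\notin\mathcal L$. Applying the map
$x\mapsto x/\bar x$, we see that the closure of $T(K)$ contains the $n_1$-th
powers in $T(K_v)$ for all $v\in V'$, where
$n_1=2\cdot\lfloor2/\delta\rfloor!$.

The $t$ with $K(t)\notin\mathcal L$ are dense in $\hGa$. Indeed, within any
coset of a subgroup of finite index, we may require $t$ to be split and
regular modulo a large prime inert in $L$, for each $L\in\mathcal L$. By
(\ref{closure}) and Lemma \ref{criterion}, no place is active. This
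contradicts Lemma \ref{exists}.
\end{proof}

\subsection{Finite quotients}

\begin{notation}\label{fixed}
Choose an open normal subgroup $\Omega$ of $\hGa$ with
$\Omega\cap C\subset N_0$. Choose a principal congruence subgroup
$U=\prod_{v\notin S}U_v$ inside $\pi(\Omega)$, and put
$\D=\Omega C_1\cap\pi^{-1}(U)$. Then $\D$ is open and normal in $\hGa$, with
$\D\cap C=C_1$ and $\D/C_1=U$. The projection $C_1\ra\Phi$ extends to
\[ \phi:\D\ra\Omega C_1/\Omega N_0=\Phi .\]

Fix a finite set $\Sigma$ of places, containing $S$, $\cA$ and the places
above $2$, with the following properties. The ring $R=O_\Sigma$ is a
principal ideal domain; $U_v=\cO_v^1\simeq SL_2(O_v)$ for $v\notin\Sigma$;
and $\cO\otimes R$ has a standard basis $1,{\bf i},{\bf j},{\bf ij}$, where
${\bf i}^2=\alpha$ and ${\bf j}^2=\beta$ are units of $R$. We identify primes
of $R$ with chosen generators. Absolute values are normalised so that
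$|a|:=\prod_{v\in\Sigma}|a|_v=\#(R/aR)$ for $0\neq a\in R$.

Choose an open normal subgroup $\D_0$ of $\hGa$, defined inside $\D$ by
congruence conditions at $\Sigma\setminus S$, and a coset
$x_0\D_0\subset\D$ such that
\begin{equation}\label{local}
\begin{array}{l}
\text{for non-central $t\in\G\cap x_0\D_0$ and $v\in\Sigma\setminus S$,}\\
\text{the maximal order of $K_v[t]$ lies in $\cO_v$.}
\end{array}
\end{equation}
This is automatic at $v\in\cA$. At the other places, take a small
neighbourhood of a regular diagonal element of $U_v$. It consists of
$SL_2(O_v)$-conjugates of regular diagonal matrices.

For $0\neq a\in R$, let $\D(a)$ and $\D_0(a)$ be the subgroups of elements
congruent to $1$ modulo $a$ at the places outside $\Sigma$. They contain
$C_1$. Fix a finite symmetric generating set of $\G$; diameters of quotients
of $\G$ refer to it. In sections 3 to 5, implied constants and the constants
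$c>0$ depend only on these data.
\end{notation}

Call a prime $q$ of $R$ \emph{good} if it is active and $K_q=\Q_p$, where
$p=|q|$ is large enough in terms of the data above.

\begin{proposition}\label{asymmetry}
For each good prime $q$ there is an open normal subgroup $\Lambda_q$ of
$\hGa$, contained in $\D(q^2)$, with the following properties.

{\rm[1]} $F_q=\D(q^2)/\Lambda_q$ is isomorphic to $\Phi^n$ with $n\ll p^6$. If
$\Phi$ is not abelian, $C_1$ maps onto $F_q$.

{\rm[2]} Call $x\in\D(q^2)$ \emph{$q$-symmetric} if $[s,x]\in\Lambda_q$ for
some $s\in\hGa$ with $\pi(s)\not\equiv\pm1\pmod q$. In each coset of $C_1$ in
$\D(q^2)$, the $q$-symmetric elements have relative measure at most
$e^{-\sqrt p}$.
\end{proposition}

\begin{proof}
Let $g\in\hG$ lift ${\rm diag}(p,p^{-1})\in G(K_q)$. We claim that
$g^{-1}\D(q^2)g\subset\D$. The inclusion holds after applying $\pi$, and
$\pi^{-1}(U)/C_1=\D/C_1\times Z$. So the obstruction is a continuous
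homomorphism $\D(q^2)/C_1\ra Z$. It vanishes on the factor at $q$, which is a
pro-$p$ group. It vanishes on the product of the other factors too. For
taking commutators with an element of that product gives a homomorphism
$G(K_q)\ra Z$, and $G(K_q)$ is perfect. This proves the claim.

Let $\Lambda_q$ be the intersection of the $\hGa$-conjugates of the kernel of
$x\mapsto\phi(g^{-1}xg)$ on $\D(q^2)$. There are at most
$[\hGa:\D(q^2)]\ll p^6$ conjugates. Each has quotient $\Phi$, onto which
$C_1$ maps. This gives [1].

Let $F_q'$ be the image of $C_1$ in $F_q$. If $\Phi=\Z/\ell$, let $W$ be the
$\mathbb F_\ell$-vector space $F_q'$. Otherwise let $W$ be the $\Q$-vector
space with the simple factors of $F_q$ as basis. The group $\hGa/\D(q^2)$ acts
on $W$. It contains the normal subgroup $\cH=\D/\D(q^2)=SL_2(\Z/p^2)$.

The action of $\cH$ is non-trivial. For otherwise $\D$ would normalise
$gN_0g^{-1}$, as $g\D g^{-1}$ does. The corresponding point of $I$ would then
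be fixed by $U_q$ and by $\pi(g)U_q\pi(g)^{-1}$. These generate $G(K_q)$,
whereas $q$ is active.

For $p\geq5$, an element of $\cH$ which is non-central modulo $p$ generates
$\cH$ as a normal subgroup. So $\left(\begin{smallmatrix}1&1\\0&1
\end{smallmatrix}\right)$ acts non-trivially on $W$. As $p\neq\ell$, it has an
eigenvalue $\zeta\neq1$ of $p$-power order. Conjugating by diagonal
matrices, we find that $\zeta^{a^2}$ is an eigenvalue for all $a$ prime to
$p$. Hence the fixed space $W^{\cH}$ has codimension at least $(p-1)/2$.

Let $s$ be as in [2], and let $\rho$ be the rank of $s-1$ on $W$. Choose
$u\in\cH$ with $[s,u]$ non-central modulo $p$. Then $\cH$ is generated by at
most $\log_2\#\cH$ conjugates of $[s,u]$. The fixed space of each has
codimension at most $2\rho$. It follows that $\rho\gg p/\log p$.

In the abelian case, $s$ fixes a proportion at most $\ell^{-\rho}$ of any
coset of $F'_q$. In the non-abelian case, if $s$ fixes $y\in F_q$, then the
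set of factors where $y$ is trivial is a union of cycles of $s$. A cycle of
length $j$ satisfies this condition with probability
$\kappa^j+(1-\kappa)^j\leq\kappa^{j-1}$, where $\kappa=1-1/\#\Phi$. So the
condition holds for a proportion at most $\kappa^\rho$ of the $y$. In both
cases the condition that we have estimated depends only on $s$ modulo
$\D(q^2)$. The relative measure in [2] is therefore
$\ll p^6e^{-cp/\log p}$, which suffices for large $p$.
\end{proof}

\begin{lemma}\label{diameter}
The group $\hGa/\D_0(a)$ has diameter $\ll\log(2|a|)$. If $q$ is good and
$q^2\mid a$, then $\hGa/(\D_0(a)\cap\Lambda_q)$ has diameter
$\ll|q|^{O(1)}\log(2|a|)$.
\end{lemma}

\begin{proof}
The congruence quotients of $\G$ form a family of expanders, by property
$(\tau)$ \cite{Cl}. So their diameters are logarithmic in their orders. If a
quotient of a group has diameter $d$, the kernel is generated by its elements
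of length at most $2d+1$. The first assertion follows, since $\hGa/\D_0(a)$
is an extension of a congruence quotient by $Z$. For the second, by
Proposition \ref{asymmetry}[1], it suffices to show that $\Phi^n$ has
diameter $\ll n^{O(1)}$ for \emph{every} generating set.

This is clear if $\Phi$ is abelian. Otherwise, let $\lambda_j$ be the least
length which suffices to produce any given value in one given coordinate,
and the value $1$ in any $2^j$ other given coordinates. Then
$\lambda_0\leq(\#\Phi)^2$. Every element of $\Phi$ is a product of at most
$\#\Phi$ commutators, and a commutator is trivial wherever either argument
is. Hence $\lambda_{j+1}\leq4(\#\Phi)\lambda_j$. The diameter is at most
$n\lambda_{\lceil\log_2n\rceil}$.
\end{proof}

\subsection{Random elements}

For $t\in\G$ and $v\in\Sigma$, let $\|t\|_v$ be the maximum of $1$ and of the
$v$-adic absolute values of the coordinates of $t$ in the standard basis.
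This is bounded unless $v\in S$ and $D$ splits at $v$.

\begin{lemma}\label{measure}
For each $m\geq2$ there is a probability measure $\nu$ on $\G$ with the
following properties.

{\rm[1]} If $\G/\G'$ is a finite quotient of diameter at most $d$, with
$d\geq1$, then $|\nu(t\G')-[\G:\G']^{-1}|\leq e^{-cm/d^2}$ for all $t$.

{\rm[2]} $\nu(t)\ll\prod_{v\in\Sigma}\|t\|_v^{-2}$. Also $\nu(t)=0$ unless
$\log\|t\|_v\ll m$ for all $v$.

{\rm[3]} If $D$ splits at $v\in S$, then
$\nu\{t:\|t\|_v\leq e^{\sqrt m}\}\ll e^{-cm}$.
\end{lemma}

\begin{proof}
Let $\cF$ be a relatively compact fundamental domain for $\G\backslash G_S$,
and give it Haar measure $1$. Let $B=\prod B_v$ be a large compact symmetric
generating neighbourhood of $1$ in $G_S$. Let $\omega=\prod\omega_v$ be its
characteristic function, normalised to have integral $1$. We take $B$ so
large that $\omega*\omega\geq c$ on $\cF^{-1}w\cF$, for $w=1$ and for each
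generator $w$. Put
\[ \nu(t)=\int_\cF\int_\cF\omega^{*2m}(x^{-1}ty)\,dx\,dy .\]
This is the probability that $xg\in t\cF$, when $x$ is uniform in $\cF$ and
$g$ has density $\omega^{*2m}$.

[1] Let $P$ be right convolution by $\omega*\omega$ on
$L^2(\G'\backslash G_S)$. It is a positive self-adjoint operator. For $h$ of
mean zero and $w\in\G$, define $e(w)\geq0$ by
\[ e(w)^2=\sum_{\gamma\in\G'\backslash\G}\int_\cF\int_\cF
|h(\gamma x)-h(\gamma wy)|^2\,dx\,dy .\]
Then $e(ww')\leq e(w)+e(w')$. If $w$ is $1$ or a generator, then
$e(w)^2\ll\langle(1-P)h,h\rangle$. The mean of $e(w)^2$ over $\G/\G'$ is
$2\|h\|^2$. Hence $\|h\|^2\ll d^2\langle(1-P)h,h\rangle$, and $P$ has norm at
most $1-c/d^2$ on functions of mean zero. Now $\nu(t\G')$ is the matrix
coefficient of $P^m$ between the characteristic functions of $\G't\cF$ and
$\G'\cF$. Both have norm $1$, and [1] follows.

[2] The assertion about the support is clear. Replace the first and last
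factors of $\omega^{*2m}$ by the normalised characteristic function of a
sufficiently large fixed compact set. This gives a probability density $f$
such that $\nu(t)\ll f(g)$ for all $g\in BtB$. So
$\nu(t)\ll{\rm vol}(BtB)^{-1}$. By the Cartan decomposition,
${\rm vol}(BtB)\gg\prod\|t\|_v^2$.

[3] Since $G(K_v)$ is not amenable, $\|\omega_v^{*2m}\|_2\ll e^{-cm}$. If
$\|t\|_v\leq e^{\sqrt m}$, then $g_v$ lies in a fixed set of volume
$e^{O(\sqrt m)}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{An application of genus theory}

\subsection{Counting in boxes}

The ring $R$ is a lattice in $K_\Sigma=\prod_{v\in\Sigma}K_v$. A \emph{box}
is a set $\{x\in K_\Sigma:|x|_v\leq X_v\text{ for all }v\}$. The $X_v$ are its
sides, and $\prod X_v$ is its \emph{size}. Dirichlet's unit theorem allows
us to rescale a box by the square of a unit, so as to give it any desired
shape up to bounded factors. This has two standard consequences.

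\begin{enumerate}
\item[(B1)] A residue class modulo $a$ in $R$ has $\ll1+A/|a|$ elements in a
box of size $A$.
\item[(B2)] For each $i\geq0$ there is a box $B_i$ of size $\asymp2^i$ with
the following property. Any $a\in R$ with $2^i\leq|a|<2^{i+1}$ can be moved
into $B_i$ by the square of a unit. Each $|a|_v$ is then comparable to the
corresponding side of $B_i$.
\end{enumerate}
We write $\sigma_0(n)$ for the number of ideals of $R$ dividing $n$.

\begin{lemma}\label{ternary}
Let $d\in R$, and let $B$ be a box of size $W\geq2$. The equation
$\alpha w_1^2+\beta w_2^2-\alpha\beta w_3^2=d$ has $\ll W(\log W)^{O(1)}$
solutions in $(B\cap R)^3$, uniformly in $d$.
\end{lemma}

\begin{proof}
Fix $w_1$ and put $n=d-\alpha w_1^2$. If there is a solution, then
$|n|\ll W^2$. As $\alpha$ is not a square, $n=0$ accounts for at most two
solutions in all. Let $n\neq0$. The element $\xi=w_2+w_3\sqrt\alpha$ has norm
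$n/\beta$, so there are at most $\sigma_0(n)$ possibilities for the ideal
which it generates in $R[\sqrt\alpha]$. The box bounds each absolute value
of $\xi$ above $\Sigma$ from above, and their product is at least $1$. So
their logarithms lie in fixed intervals of length $O(\log W)$. By the unit
theorem, each ideal arises from $\ll(\log W)^{O(1)}$ elements $\xi$.

We now use van der Corput's device. Apart from at most one prime factor,
$n$ is a product of three divisors of norm at most $|n|^{1/2}$; to see this,
merge factors for as long as possible. Hence
$\sigma_0(n)\leq2\sum\sigma_0(e)^3$, summed over ideals $(e)$ dividing $n$ with
$|e|\ll W$. The congruence $\alpha w^2\equiv d$ has at most
$2|r|^{\lfloor j/2\rfloor}$ roots modulo a prime power $r^j$. By (B1), the sum
of $\sigma_0(n)$ over $w_1$ is therefore
\[ \ll W\prod_{|r|\ll W}\Big(1+\sum_{j\geq1}2(j+1)^3|r|^{-\lceil j/2\rceil}\Big)
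\ll W(\log W)^{O(1)}. \qedhere\]
\end{proof}

\begin{lemma}\label{kloosterman}
Let $b,M\in R$ be non-zero and coprime, with $b$ square-free. Take two boxes
of sizes $A_1,A_2\gg|M||b|^{9/10}$. The number of pairs $(a,a')\in R^2$ in
their product which lie in a given class modulo $M$ and satisfy
$aa'\equiv4\pmod b$ is $\ll A_1A_2/(|M|^2|b|)$.
\end{lemma}

\begin{proof}
As $R$ is principal, it is its own annihilator for a suitable character
$\psi$ of $K_\Sigma$. By rescaling a fixed function, we obtain Schwartz--Bruhat
functions $f_i\geq0$, at least $1$ on the respective boxes, such that
$\widehat f_i$ is $O(A_i)$ and is supported in a box of size $O(1/A_i)$. By
Poisson summation, the number in question is
\[ \ll\frac{A_1A_2}{|bM|^2}\sum_{h_1,h_2}\Big|\sum_{(a,a')}
\psi\Big(\frac{h_1a+h_2a'}{bM}\Big)\Big| .\]
The inner sum is over the permitted classes modulo $bM$. The $h_i\in R$ range
over boxes of size $\ll|b|^{1/10}$, so there are $\ll|b|^{1/5}$ pairs. The pair
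$(0,0)$ contributes at most $|b|$. For any other pair, the inner sum is a root
of unity times a product of Kloosterman sums over the fields $R/r$, $r\mid b$.
By Weil's bound \cite{We}, its absolute value is at most
\[ \sigma_0(b)\,|b|^{1/2}\,|\gcd(h_1,h_2,b)|^{1/2}\ll|b|^{3/5} .\]
So the sum over all pairs is $\ll|b|$.
\end{proof}

\subsection{Exceptional traces}

\begin{notation}
Let $\cQ$ be a set of $k\geq1$ primes of $R$ such that
\begin{equation}\label{detect}
\text{a unit of $R$ which is a square modulo every $q\in\cQ$ is a square.}
\end{equation}
Let $Q$ be the product of these primes, and $M=Q^5$. Implied constants do not
depend on $\cQ$. For $\tau\in R$ with $\tau\equiv2-Q^4\pmod M$, put
\[ n_+=2+\tau,\qquad n_-=(2-\tau)/Q^4 .\]
Then $n_+\equiv4$ and $n_-\equiv1$ modulo $Q$. Also $n_++Q^4n_-=4$, so $n_+$
and $n_-$ are coprime. We call such a $\tau$

\begin{itemize}
\item \emph{rough} if $n_+n_-$ has no prime factor of norm less than $|M|$;
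\item \emph{clean} if it is rough and $n_+n_-$ is square-free;
\item \emph{exceptional} if it is clean and $n_+n_-$ has a divisor $e\in R$
which is a square modulo every $q\in\cQ$, and whose class in $K^*/K^{*2}$ is
not that of $1$, $n_+$, $n_-$ or $n_+n_-$.
\end{itemize}
\end{notation}

\begin{proposition}\label{exceptional}
A box with all sides at least $1$ and of size $X\geq|M|^{100}$ contains
$\ll2^{-k}X(\log X)^2/|M|$ exceptional elements.
\end{proposition}

\begin{proof}
Let $\tau$ be exceptional. Write $e=ab$ with $a\mid n_+$ and $b\mid n_-$. We may
replace $a$ by $n_+/a$, or $b$ by $n_-/b$. So we may assume that
$|a|,|b|\ll\sqrt X$. We may also multiply $a$ and $b$ by squares of units. By
(\ref{detect}), they are not both units. By roughness, whichever of them is
not a unit has norm at least $|M|$.

Suppose first that $a$ is a unit. It then has $O(1)$ values modulo squares.
Move $b$ into one of the $O(\log X)$ boxes $B_i$ of (B2), where $2^i\gg|M|$. Since
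$ab$ is a non-zero square modulo each $q$, the element $b$ lies in one of at
most $2^{-k}|Q|$ classes modulo $Q$. By (B1) there are $\ll2^{i-k}$ choices for
$b$. Each determines $\tau$ modulo $bM$, which leaves $\ll X/(2^i|M|)$ values of
$\tau$. The total is $\ll2^{-k}X(\log X)/|M|$.

Suppose now that $a$ is not a unit. Fix $b$, and fix $i$ such that $a$ has been
moved into $B_i$. Then $a$ and $a'=n_+/a$ lie in boxes of sizes
$A_1\asymp2^i\gg|M|$ and $A_2\asymp X/2^i\gg\sqrt X$. We have
\[ aa'\equiv4\pmod b,\qquad aa'\equiv4-Q^4\pmod M ,\]
and $ab$ is a non-zero square modulo each $q$. So $(a,a')$ lies in one of at
most $2^{-k}|M|$ classes modulo $M$.

We claim that each class contains $\ll X/(|M|^2|b|)$ pairs. If $A_2\geq|bM|$,
this follows from (B1): there are $\ll A_1/|M|$ choices for $a$, and each
determines $a'$ modulo $bM$. If $A_2<|bM|$, then
$A_1\gg X/|bM|\gg\sqrt X/|M|$. As $X\geq|M|^{100}$, both $A_1$ and $A_2$ are
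$\gg|M||b|^{9/10}$, and the claim follows from Lemma \ref{kloosterman}.

The pair $(a,a')$ determines $\tau$. There are $O(\log X)$ values of $i$, and the
sum of $1/|b|$ over the possible $b$, modulo squares of units, is $O(\log X)$.
This proves the proposition.
\end{proof}

The next lemma is the only place where the rank has to be at least two.

\begin{lemma}\label{genus}
Let $t\in\G\cap x_0\D_0$ be congruent to $1$ modulo $Q^2$. Suppose that its
reduced trace $\tau$ is clean and not exceptional, and that two places of $S$
split in $L=K(t)$. Then there are $s\in\G$ commuting with $t$, and $q\in\cQ$,
such that $s\not\equiv\pm1\pmod q$.
\end{lemma}

\begin{proof}
The element $y=(t-1)/Q^2$ of $\cO\otimes R$ has the square-free discriminant
$-n_+n_-$. So $R[y]$ is the maximal $R$-order of $L$, and the primes of $R$ not
dividing $n_+n_-$ are unramified in $L$. Together with (\ref{local}), this shows
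that the group $\cU$ of $S$-units of $L$ of norm one lies in $\G$. By the unit
theorem, the rank of $\cU$ is the number of places of $S$ which split in $L$. As
$-1\in\cU$, we get $\#(\cU/\cU^2)\geq8$.

Write $s\in\cU$ as $x/\bar x$ with $x\in L^*$, and let $\theta(s)$ be the class of
$x\bar x$ in $K^*/K^{*2}$. This defines a homomorphism. If $x\bar x=z^2$ with
$z\in K$, then $s=(x/z)^2$ and $x/z\in\cU$. So $\theta$ is injective on
$\cU/\cU^2$. Since $x/\bar x$ is a unit, $x\bar x$ has even valuation at every
prime of $R$ which is unramified in $L$. As $R$ is principal, $\theta(s)$ is
represented by a divisor of $n_+n_-$.

Choose $s$ with $\theta(s)$ different from $1,n_+,n_-,n_+n_-$. Since $\tau$ is not
exceptional, there is $q\in\cQ$ such that $\theta(s)$ is not a square in $K_q$. If
$s\equiv1\pmod q$, we could take $x=1+s$, and $x\bar x=2+\tr s\equiv4$ would be a
square in $K_q$. Taking $x=t-\bar t$ gives $\theta(-1)=4-\tau^2=Q^4n_+n_-$, which
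is also a square in $K_q$. So $s\equiv-1\pmod q$ is impossible as well.
\end{proof}

\section{Proof of centrality when $G=SL_1(D)$}

We shall find $t\in\G$ which satisfies the hypotheses of Lemma \ref{genus} and
is not $q$-symmetric for any $q\in\cQ$. This contradicts the conclusion of that
lemma, and so proves Theorem \ref{quaternion}. Let $v_1,v_2\in S$ be two places
at which $D$ splits.

\subsection{Choice of the primes}

By Lemma \ref{density}, there are arbitrarily large $Y$ such that nine tenths of
the primes with norm in $[Y,2Y]$ are good. Take such a $Y$, and put
\[ k=\lfloor Y^{1/3}\rfloor,\qquad m=\lfloor e^{\sqrt k}\rfloor .\]
The group $R^*/R^{*2}$ is finite, and each non-square unit is a non-square modulo
asymptotically half of the primes in this range. So we can choose a set $\cQ$ of
$k$ good primes with norms in $[Y,2Y]$ which satisfies (\ref{detect}). Note that
\[ Y\asymp(\log m)^6,\qquad 2^k\leq|M|,\qquad \log|M|\ll(\log m)^3 ,\]
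and that $2^k$ grows faster than any power of $m$.

Let $\nu$ be the measure of Lemma \ref{measure}, viewed on $\hGa$, and let $\mu$
be the Haar probability measure of $\hGa$. A quotient of $\hGa$ of diameter
$(\log m)^{O(1)}$ has order at most $\exp((\log m)^{O(1)})$. By Lemma
\ref{measure}[1], every set $A$ pulled back from such a quotient satisfies
\begin{equation}\label{equidistribution}
\nu(A)=\mu(A)+O(\exp(-m^{2/3})).
\end{equation}

Let $\Xi$ be the set of $x\in x_0\D_0$ such that
\[ x\equiv1\pmod{Q^2},\qquad \tr x\equiv2-Q^4\pmod M \]
at the places outside $\Sigma$. It is a union of cosets of $\D_0(M)$. Put
$\eta=\mu(\Xi)$. At $q\in\cQ$, write $x=1+Q^2y$. Then $\tr x=2-Q^4\det y$, and $y$
modulo $q$ is uniformly distributed among the matrices of trace zero. Exactly
$p^2\pm p$ of these have determinant $1$, where $p=|q|$. So the condition at $q$
has measure $p^{-7}(1+O(1/p))$. Since $k\leq Y$, we get
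\[ \eta\asymp|Q|^{-7}\geq\exp(-O((\log m)^3)).\]

\subsection{Many traces are rough}

For a prime $r\nmid Q$ of $R$ with $|r|<|M|$, let $A_r$ be the event that
$\tr x\equiv\pm2\pmod r$. The trace of an element of $\Xi\cap\G$ is rough exactly
when none of these events occurs. Under $\mu$, conditioned on $\Xi$, they are
independent, with probabilities $g(r)=2|r|/(|r|^2-1)\leq3/4$. We have
$\sum g(r)\ll\log\log m$, so $\prod(1-g(r))\geq(\log m)^{-O(1)}$.

Apply inclusion and exclusion, truncated at an odd order $j$ with
$|j-\log m|\leq1$; this gives a lower bound. There are
$\exp((\log m)^{O(1)})$ terms. By Lemma \ref{diameter},
(\ref{equidistribution}) applies to each of them. Hence
\[ \nu\{t\in\Xi:\tr t\text{ is rough}\}\geq
\eta\Big(\prod(1-g(r))-\frac{(\sum g(r))^{j+1}}{(j+1)!}\Big)-O(e^{-\sqrt m}).\]
The fraction is at most $1/m$ for large $Y$. Therefore
\begin{equation}\label{lower}
\nu\{t\in\Xi:\tr t\text{ is rough}\}\geq\eta/m .
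\end{equation}

\subsection{Few elements are symmetric}

The set $\Xi$ is a union of cosets of $C_1$ in $\D(q^2)$, for each $q\in\cQ$. Its
$q$-symmetric elements form a union of cosets of $\D_0(M)\cap\Lambda_q$.
Proposition \ref{asymmetry}, Lemma \ref{diameter} and (\ref{equidistribution})
give
\begin{equation}\label{symmetric}
\nu\{t\in\Xi:t\text{ is $q$-symmetric for some }q\in\cQ\}\ll k\,e^{-\sqrt Y}\eta .
\end{equation}

\subsection{Few traces are bad}

Call a rough $\tau$ \emph{bad} if it is not clean, or is exceptional, or if
$\tau^2-4$ is a non-square in $K_{v_1}$ or in $K_{v_2}$.

By Lemma \ref{measure}[3], we may discard the $t$ with
$\|t\|_{v_i}\leq e^{\sqrt m}$ for $i=1$ or $2$, at a cost of $O(e^{-cm})$. By
Lemma \ref{measure}[2], the rest of the support of $\nu$ is covered by $m^{O(1)}$
shells of the form
\[ X_v\leq\|t\|_v<2X_v\qquad(v\in\Sigma),\]
with $X_v\geq1$. Fix such a shell and put $X=\prod X_v$. Then $X_{v_1},X_{v_2}\gg
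e^{\sqrt m}$, so that $X\geq|M|^{100}$. Also $\log X\ll m$, and $\nu(t)\ll X^{-2}$
on the shell. The traces lie in a box with sides $\asymp X_v$. We count the bad
ones.

If $\tau^2-4$ is a non-square in $K_{v_i}$, then $|\tau|_{v_i}\ll1$. By (B1), this
happens for $\ll1+Xe^{-\sqrt m}/|M|$ values of $\tau$. If $\tau$ is rough but not
clean, then $r^2$ divides $n_+$ or $n_-$ for a prime $r$ with
$|M|\leq|r|\ll\sqrt X$. By (B1), this happens for
\[ \ll\sum_r\Big(1+\frac{X}{|M||r|^2}\Big)\ll\sqrt X+\frac X{|M|^2} \]
values. Adding the bound of Proposition \ref{exceptional}, we find
$\ll2^{-k}m^2X/|Q|^5$ bad traces in all.

An element $t\in\Xi\cap\G$ of trace $\tau$ is determined by the pure quaternion
$w=(2t-\tau)/Q^2$, which satisfies $w^2=-n_+n_-$. If $t$ is in the shell, the
coordinates of $w$ are elements of $R$ in a box of size $\asymp X/|Q|^2$. By Lemma
\ref{ternary}, each $\tau$ arises from $\ll m^{O(1)}X/|Q|^2$ such elements $t$.
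The shell thus contributes
\[ \ll X^{-2}\cdot\frac{m^{O(1)}X}{|Q|^2}\cdot\frac{2^{-k}m^2X}{|Q|^5}
\ll m^{O(1)}2^{-k}\eta .\]
Summing over the shells, we obtain
\begin{equation}\label{bad}
\nu\{t\in\Xi:\tr t\text{ is bad}\}\ll m^{O(1)}2^{-k}\eta .
\end{equation}

The right hand sides of (\ref{symmetric}) and (\ref{bad}) are $o(\eta/m)$ as
$Y\ra\infty$. By (\ref{lower}), for large $Y$ there is $t\in\Xi\cap\G$ whose trace
is rough and not bad, and which is not $q$-symmetric for any $q\in\cQ$. This is
the element that we wanted. Theorem \ref{quaternion} is proved. \qed

\section{When the symmetric space is Hermitian}

We now assume the hypotheses of Theorem \ref{hermitian}, and keep the notation
of section 2.

\subsection{Canonical models}

Let $H=R_{K/\Q}G$, and let $\cX$ be its Hermitian symmetric domain. There is a
Shimura datum $(H_1,\cX_1)$ such that $H_1$ has derived group $H$ and $\cX$ is a
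component of $\cX_1$ \cite[2.5]{De}. Its Shimura variety has a canonical model over
its reflex field (\cite{De}, \cite{Bo}, \cite{Mi}). The neutral component $\cS$ is
the inverse limit of the congruence quotients of $\cX$, and
\[ \cS(\C)=H(\Q)\backslash\cX\times H(\A_f) .\]
Let $\mathcal G$ be the stabiliser of $\cS$ in the absolute Galois group of the
reflex field. Then $\cS$, together with the right action of $H(\A_f)$, is defined
over the fixed field of $\mathcal G$.

We use the reciprocity law which defines the canonical model, in the following
form. Let $h\in\cX$ factor through a maximal $\Q$-torus $T_1$ of $H_1$. Let
$\lambda$ be the cocharacter attached to $h$, and $L$ the splitting field of $T_1$.
Let $r:R_{L/\Q}\mathbb G_m\ra T_1$ be the homomorphism which on cocharacters sends
$\gamma\in\Gal(L/\Q)$ to $\gamma\lambda$. Then for every finite idele $a$ of $L$
there is $\sigma\in\Gal(\overline\Q/L)$ with $\sigma[h,1]=[h,r(a)]$.

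Call $t\in H(\Q)$ \emph{special} if it is regular semi-simple, its centraliser $T$
in $H$ has $T(\R)$ compact, and the image of the Galois group acting on the
cocharacters of $T$ contains the Weyl group of $H$. In this case $T(\R)$ fixes a
point $h\in\cX$, and $h$ factors through the centraliser $T_1$ of $T$ in $H_1$.

\begin{lemma}\label{dense}
The special elements of $\G$ are dense in $\hGa$.
\end{lemma}

\begin{proof}
Take a coset of a subgroup of finite index in $\G$. We use the method of
\cite[Theorem 3.1]{PR4}. For each conjugacy class in the Weyl group of $H$, choose
a different large prime $p$ at which $H$ splits. Choose also an unramified maximal
$\Q_p$-torus on which Frobenius acts by an element of that class. The regular
elements conjugate into this torus meet $H(\Z_p)$ in a non-empty open set. By strong
approximation, our coset contains a smaller coset $t_0\G'$ satisfying all these
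conditions. For its elements, the Galois image meets every conjugacy class of the
Weyl group, and so contains that group.

Since $G$ is isotropic at some finite place of $S$, strong approximation shows that
$\G$ is dense in $H(\R)$. As $H(\R)$ is connected, $t_0\G'$ is dense in it too. The
regular elements with compact centraliser form a non-empty open subset of $H(\R)$,
and the lemma follows.
\end{proof}

\begin{lemma}\label{reciprocity}
There is $n_1\geq1$ with the following property. For every special $t$, with $T$
and $h$ as above, and every $x\in T(\A_f)$, there is $\sigma\in\mathcal G$ with
$\sigma[h,1]=[h,x^{n_1}]$.
\end{lemma}

\begin{proof}
The projection of $\lambda$ to some absolutely simple factor of the adjoint group
is non-trivial. The vectors $w\lambda-\lambda$, with $w$ in the Weyl group of that
factor, span its rational cocharacter space, by irreducibility. The Galois group
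permutes the factors transitively. So the image of $r$ contains $T$. By Maschke's
theorem, there is a $\Q$-homomorphism $j:T\ra R_{L/\Q}\mathbb G_m$ such that
$r(j(x))=x^{n_1}$, for some $n_1\geq1$.

The least such $n_1$ depends only on $\lambda$ and on the Galois image in the
automorphism group of the root datum of $H_1$. The first lies in a fixed orbit of
the Weyl group. The second lies in a fixed finite group. So one $n_1$ serves for
all $t$. Apply the reciprocity law to $a=j(x)$. The resulting $\sigma$ maps one
point of $\cS$ into $\cS$, and therefore lies in $\mathcal G$.
\end{proof}

\subsection{Non-congruence covers}

Let $\widehat H$ be the completion of $H(\Q)$ with respect to its arithmetic
subgroups. Let $C_H$ be the kernel of $\widehat H\ra H(\A_f)$.

\begin{proposition}\label{galois}
Let $N$ be an open normal subgroup of $C_H$, and let $J_H$ be the intersection of
its $\widehat H$-conjugates. There is $n\geq1$ such that for every special $t$, with
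centraliser $T$, and every $x\in T(\A_f)$, the element $x^n$ has a lift to
$\widehat H/J_H$ which commutes with $t$.
\end{proposition}

\begin{proof}
Let $\widehat\cS$ be the inverse limit of the quotients of $\cX$ by all torsion-free
arithmetic subgroups. Its complex points are
$H(\Q)\backslash\cX\times\widehat H$. By the Riemann existence theorem, it is the
universal pro-\'etale cover of $\cS$, with group $C_H$. In characteristic zero,
fundamental groups do not change under extension of an algebraically closed ground
field. So $\widehat\cS$ and the action of $\widehat H$ descend to $\overline\Q$. We
have the exact sequence of profinite fundamental groups
\[ 1\ra C_H\ra\Pi\ra\mathcal G\ra1 ,\]
where $\Pi$ acts on $\widehat\cS$ by semi-linear automorphisms. View
$g\in\widehat H$ as an automorphism of $\widehat\cS$. Since $\mathcal G$ commutes
with $H(\A_f)$ on $\cS$, for every $\gamma\in\Pi$ we have
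\begin{equation}\label{cocycle}
\gamma g\gamma^{-1}\in gC_H .
\end{equation}

Some open normal subgroup of $\Pi$ meets $C_H$ inside $N$. Let $n_2$ be its index,
and put $n_3=\#(C_H/N)$. For $\gamma\in\Pi$, the element $\gamma^{n_2}$ normalises
$N$ and acts trivially on $C_H/N$. By (\ref{cocycle}), it normalises every
$gNg^{-1}$, and acts on $C_H/gNg^{-1}$ by an inner automorphism. Hence
$\gamma_1=\gamma^{n_2n_3}$ acts on $\mathcal Y=\widehat\cS/J_H$, and commutes with
the covering group $C_H/J_H$. This group has exponent dividing $n_3$. On
$\mathcal Y$, write $\gamma_1g\gamma_1^{-1}=gc$ with $c\in C_H/J_H$. Then
$\gamma_1^{n_3}g\gamma_1^{-n_3}=gc^{n_3}=g$. Thus \emph{for every $\gamma\in\Pi$,
the element $\gamma^{n_2n_3^2}$ commutes with the action of $\widehat H$ on
$\mathcal Y$.}

Put $n=n_1n_2n_3^2$. Given $t$ and $x$, let $\gamma\in\Pi$ lift the element $\sigma$
of Lemma \ref{reciprocity}, and put $\gamma_2=\gamma^{n_2n_3^2}$. Let $y=[h,1]$ in
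$\mathcal Y$. It is a $\overline\Q$-point, because its image in $\cS$ is one. The
image of $\gamma_2(y)$ in $\cS$ is $[h,x^n]$. So $\gamma_2(y)=ye$ for some lift
$e\in\widehat H/J_H$ of $x^n$. As $t$ fixes $h$, we have $yt=y$. Therefore
\[ yet=\gamma_2(y)t=\gamma_2(yt)=ye .\]
The stabiliser of $y$ in $\widehat H/J_H$ is contained in $H(\Q)$, so
$ete^{-1}\in H(\Q)$. Its image in $H(\A_f)$ is $x^ntx^{-n}=t$. Hence $ete^{-1}=t$.
\end{proof}

\subsection{Proof of Theorem \ref{hermitian}}

The identity map of $G(K)$ extends to a continuous homomorphism
$\widehat H\ra\hG$. It is compatible with the adelic projections, and so maps $C_H$
into $C$. Let $N$ be the inverse image in $C_H$ of the intersection of the
$C$-conjugates of $N_0$. Since $G(K)$ is dense in $\hG$, the group $J_H$ maps into
$J$. We thus have a homomorphism $\widehat H/J_H\ra E$.

By Proposition \ref{galois}, for every special $t\in\G$ and every $v\notin S$, the
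group $\pi(Z_E(t))$ contains the $n$-th powers in $T_t(K_v)$. By Lemmas \ref{dense}
and \ref{criterion}, no place is active. This contradicts Lemma \ref{exists}. Hence
$C$ is central, and it is trivial by (G2). \qed

\end{document}
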